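\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,theorem}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}[section]
\newtheorem{property}{Property}[section]
\newtheorem{claim}{Claim}
\newenvironment{proof}[1]{\begin{trivlist}\item[]{\em Proof of #1:}}{\hfill$\Box$\end{trivlist}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\la}{\lambda}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Uniform one-dimensional approximation of eigenfunctions\\ on convex domains in all dimensions}
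\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare the low Dirichlet eigenfunctions of a convex domain in $\R^n$ with those of the ordinary differential operator whose potential is the first eigenvalue of the cross-sections. Let $L\gg\ell$ be the two longest length scales of the ground state. We show that the operator determines the eigenvalues to within $C\ell/L^3$, and the position of the central part of the first nodal set to within $C\ell$. Both orders are optimal, and nothing is assumed about the regularity or eccentricity of the cross-sections. In three dimensions the operator also locates the maximum of the ground state to within $C\ell$. These results extend the planar theorems of Jerison and Grieser--Jerison. We also show that the statement about the maximum is false in every dimension $n\geq8$.
\end{abstract}

\section{Introduction}

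Let $\Om\subset\R^n$, $n\geq2$, be a bounded convex domain, with Dirichlet eigenvalues $\la_1<\la_2\leq\cdots$ and $L^2$-normalised eigenfunctions $u_k$. We write $\la=\la_1$ and $u=u_1>0$. Our goal is to read off the eigenvalues, the nodal set of $u_2$ and the maximum of $u$ from a one-dimensional problem, with errors that are uniform over all convex domains.

Given a unit vector $e$, write points as $z=(x,y)$, with $x=z\cdot e$ and $y\in e^{\perp}$. The maximum point of $u$ is denoted by $z^*=(x^*,y^*)$.

\begin{defn}
Let $E(x)$ be the first Dirichlet eigenvalue of the cross-section $\{y:(x,y)\in\Om\}$, and $\psi(x,\cdot)$ its positive $L^2$-normalised eigenfunction. Set
\[
\mathcal L=-\frac{d^2}{dx^2}+E(x),
\]
with Dirichlet conditions on the projection of $\Om$. Its eigenvalues are $\mu_k$ and its $L^2$-normalised eigenfunctions are $\vphi_k$. We let $x_1$ be the maximum point of $\vphi_1>0$, and $x_2$ the zero of $\vphi_2$. Finally, $J=\{\vphi_1\geq\frac12\max\vphi_1\}$, and for $k\geq2$, $J_k$ is the interval between the outermost critical points of $\vphi_k$.
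\end{defn}

In the plane the cross-sections are intervals, and the comparison between $\Om$ and $\mathcal L$ is well understood.

\begin{thm}[Jerison \cite{Je1}, Grieser--Jerison \cite{GJ2}]\label{thm:GJ}
Let $n=2$, and suppose that the shortest projection of $\Om$ is onto the $y$-axis and has length $1$. Then, for an absolute constant $C$, we have $0\leq\la_1-\mu_1\leq C(\mu_1-\pi^2)^{3/2}$, the nodal line of $u_2$ lies in $\{|x-x_2|\leq C\}$, and $|x^*-x_1|\leq C$.
\end{thm}

Beck \cite{Be1} builds on these estimates to describe the level sets of $u$ near the maximum, and asks how much of the planar theory survives in higher dimensions. The difficulty is that a cross-section now has $n-1$ length scales, whose ratios are arbitrary. Its ground state is not explicit, and a displacement which is negligible on the longest of these scales can change it completely.

To state our results, place the origin at the centre of mass of $u^2\ud z$, and let $\Sigma$ be the covariance matrix of this measure.

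\begin{defn}
The two largest eigenvalues of $\Sigma$ are $L^2\geq\ell^2$, and $\eta=\ell/L$. The direction $e$ is $\Lambda$-admissible if
\[
\la-\inf E\leq\Lambda L^{-2},\qquad \la-\mu_1\leq\Lambda\ell L^{-3}.
\]
\end{defn}

By log concavity, $L$ and $\ell$ are comparable to the two longest axes of the John ellipsoid of $\{u>\frac12\max u\}$. In the plane they are comparable to Jerison's length scale and to the inradius. Every direction satisfies $\inf E\leq\mu_1\leq\la$. So, once admissible directions are known to exist, they are the directions which nearly maximise both $\inf E$ and $\mu_1$, two quantities computed from the cross-sections.

\begin{thm}\label{thm:main}
\emph{(a)} An eigenvector of $\Sigma$ with eigenvalue $L^2$ is $\Lambda$-admissible, with $\Lambda$ depending only on $n$.

\smallskip\noindent
Now let $e$ be any $\Lambda$-admissible direction, and $k\geq1$. There exist $c,C>0$, depending only on $n$, $\Lambda$ and $k$, such that the following hold when $\eta\leq c$.

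\smallskip\noindent
\emph{(b)} With a suitable choice of signs, $\int|u_k-\vphi_k\psi|^2\ud z\leq C\eta$, and
\[
-C\ell^3L^{-5}\leq\la_k-\mu_k\leq C\ell L^{-3}.
\]
\emph{(c)} The function $\rho(x)=(\int u(x,y)^2\ud y)^{1/2}$ satisfies $|\rho'/\rho-\vphi_1'/\vphi_1|\leq C\ell L^{-2}$ on $J$, and it attains its maximum within $C\ell$ of $x_1$.

\smallskip\noindent
\emph{(d)} Every zero $(x,y)\in\Om$ of $u_2$ with $x\in J_2$ satisfies $|x-x_2|\leq C(\ell+|y|)$. If all cross-sections have diameter at most $d\leq cL$, then the entire nodal set lies in $\{|x-x_2|\leq Cd\}$.
\end{thm}

The proof also shows that $L^{-2}$ is comparable to $\mu_2-\mu_1$, and $\ell^{-2}$ to the spectral gap of the cross-section at $x_1$. The hypothesis $\eta\leq c$ says only that the ground state has one distinguished long direction. The remaining $n-2$ scales are unrestricted.

Part (c) locates the heaviest cross-section in every dimension. For the maximum of $u$ itself, the answer depends on the dimension.

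\begin{thm}\label{thm:max}
Let $e$ be $\Lambda$-admissible and $\eta\leq c$, with $c,C$ depending only on $n$ and $\Lambda$.

\smallskip\noindent
\emph{(a)} In every dimension, $|x^*-x_1|\leq CL\eta^{1/(2n+4)}$.

\smallskip\noindent
\emph{(b)} If $n=3$, then $|x^*-x_1|\leq C\ell$.

\smallskip\noindent
\emph{(c)} If $n\geq8$, there are convex domains with $\eta$ arbitrarily small such that, for $e$ as in Theorem \ref{thm:main}(a),
\[
|x^*-x_1|\geq cL\eta^{6/(n-1)}.
\]
In particular, $|x^*-x_1|/\ell$ is unbounded.
\end{thm}

We have not decided whether (b) holds for $4\leq n\leq7$.

The errors $\ell L^{-3}$ and $\ell$ in these theorems cannot be improved. Grieser and Jerison \cite{GJ3} construct pairs of planar domains with the same operator $\mathcal L$ whose eigenvalues, nodal lines and maxima differ by these amounts. Taking products with a small cube gives examples in every dimension, and shows that for $n\geq3$ one cannot replace $\ell$ by the inradius.

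We next describe the closest earlier work. For the Neumann problem, a one-dimensional approximation in all dimensions is due to Choi, Jerison and Kim \cite{CJK} (see also \cite{Hu}). There the cross-sectional ground state is constant, so the difficulty above does not arise. For the Dirichlet problem, Jerison \cite{Je2} showed that the first nodal set of a long convex domain meets the boundary, and Sun \cite{Su} has recently shown this for all convex domains. The width of the planar nodal line is estimated in \cite{GJ1}. Beck found the length scales of the ground state for a class of two-dimensional Schr\"odinger operators \cite{Be2}, and bounded $\la-\inf E$ in all dimensions in terms of the John ellipsoid of $\Om$ \cite{Be3}. Adiabatic approximations such as \cite{FS}, \cite{LT} treat a fixed shape which is collapsed, with constants depending on that shape.

Several tools are borrowed. The operator $\mathcal L$ and the test functions $\vphi_k\psi$ are the analogues of those in \cite{Je1}. The factorisation in Property \ref{prop:factor} goes back to Hunter \cite{Hun}, and the use of the operator $\cA$ below to Helffer and Sj\"ostrand \cite{HS}. Identities of the type \eqref{eqn:B3} belong to the calculus of iterated gradients \cite{Le}. Faifman and Polterovich \cite{FP} prove a convexity property of $\la$ under linear deformations, by way of the Gaussian B-theorem. Our inequality \eqref{eqn:theta} is a related one, for deformations of rank one.

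Section \ref{sec:strategy} explains the method and collects preliminary facts. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Theorem \ref{thm:max} in Section \ref{sec:max}.

\section{Strategy and ingredients of the proofs}\label{sec:strategy}

The cost of using $\vphi_k\psi$ as a test function is $\int\vphi_k^2(\pa_x\psi)^2$, and we have to bound it using convexity alone. The function $E$ is convex \cite{BL}, and we make this quantitative: up to a translation of the cross-section, $\int(\pa_x\psi)^2\ud y\leq C\ell^2E''$. We then add linear potentials in $y$, which preserve convexity, to show that the translation is almost linear in $x$. Both steps must be uniform in the short scales. This is provided by Proposition \ref{prop:form}, which allows us to replace the Hessian of $-\log u$ by a constant matrix in the relevant quadratic form.

The symbols $\lesssim$ and $\asymp$ involve constants depending only on $n$, $\Lambda$ and $k$. For a matrix $M$ we write $M[a]=a\cdot Ma$.

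Let $\cV$ be the class of smooth, uniformly convex potentials $V$ on $\R^n$ whose derivatives of order at least two are bounded. All objects in the introduction are defined for $-\Delta+V$, with cross-sectional operator $-\Delta_y+V(x,\cdot)$.

\begin{property}[Approximation]\label{prop:approx}
There are $V_j\in\cV$ for which $\la_k$, $\mu_k$, $\vphi_k$, $\rho$, $\Sigma$ and $z^*$ converge to the corresponding objects for $\Om$. Eigenfunctions of simple eigenvalues converge in $H^1(\R^n)$, and smoothly inside $\Om$. The same holds on each cross-section.
\end{property}

\begin{proof}{Property \ref{prop:approx}}
Mollify $j\,\mathrm{dist}(z,\Om)^2$ with an even kernel of radius $1/j$, and add $|z|^2/j$. Then $V_j\geq j\,\mathrm{dist}(z,\Om)^2$, and $V_j\to0$ on compact subsets of $\Om$. An $H^1$ function vanishing outside $\Om$ lies in $H^1_0(\Om)$. So Rellich's theorem and the min-max principle give convergence of eigenvalues and eigenfunctions, both in $\Om$ and in each cross-section. The convex functions $E_j$ therefore tend to $E$ locally uniformly on the projection of $\Om$, and to $\infty$ outside its closure, and the same argument applies to $\mathcal L$. The rest follows from log concavity.
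\end{proof}

We therefore work with $V\in\cV$ unless stated otherwise. Write
\[
u=e^{-w},\qquad H=D^2w,\qquad \ud m=u^2\ud z,\qquad K=\int\nabla u\otimes\nabla u\ud z=\tfrac12\int H\ud m,
\]
and let $\kappa$ be the least eigenvalue of $K$. We use $\|\cdot\|$, $\ip{\cdot}{\cdot}$ and $\|\cdot\|_p$ for $L^2(m)$ and $L^p(m)$, and $|\cdot|_2$, $(\cdot,\cdot)$ for Lebesgue measure. Set
\[
Q(U)=\int|\nabla U|^2+(V-\la)U^2\ud z,
\]
so that $Q(gu)=\|\nabla g\|^2$. The analogues of $Q$ and $K$ for the cross-section at $x$ are $Q_x$ and $K^x$. We often regard $U(x,y)$ as a function $U(x)$ with values in $L^2(\R^{n-1})$, and then $U'=\pa_xU$.

\begin{property}[Log concavity, \cite{BL}, \cite{BGVV}, \cite{KLS}]\label{prop:log}
The functions $w$, $E$ and $-\log\rho$ are convex. A centred log concave probability density $p$ with covariance $\Sigma$ satisfies
\[
p(z)\lesssim(\det\Sigma)^{-1/2}e^{-c|\Sigma^{-1/2}z|},\qquad p(z)\gtrsim(\det\Sigma)^{-1/2}\ \text{ if }|\Sigma^{-1/2}z|\leq c.
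\]
It satisfies the $L^1$ and $L^2$ Poincar\'e inequalities with length scale $C(\mathrm{tr}\,\Sigma)^{1/2}$.
\end{property}

Define $\cN=-\Delta+2\nabla w\cdot\nabla$, which is self-adjoint on $L^2(m)$. On vector fields, set
\[
\cA=\cN+2H,\qquad \fa(F)=\ip{\cA F}{F}=\|\nabla F\|^2+2\ip{HF}{F},\qquad \fb(F)=\|\cN F\|^2+4\sum_i\ip{H\pa_iF}{\pa_iF}.
\]
For $V\in\cV$, the function $w$ is uniformly convex \cite{BL}, so $m$ has Gaussian tails. By interior estimates, the derivatives of $w$ grow polynomially. The barriers $e^{C|z|}$ show that the quotients of eigenfunctions and the solutions of the linear equations used below grow at most exponentially, together with their derivatives. This justifies our integrations by parts and uses of perturbation theory. None of these qualitative bounds enters the constants.

\begin{property}[Bochner identities]\label{prop:Bochner}
We have $\nabla\cN f=\cA\nabla f$ and $\fa(\nabla f)=\|\cN f\|^2$. For every vector field $F$,
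\begin{equation}\label{eqn:B3}
\|\cA F\|^2=\fb(F)+2\ip{(D^2V)F}{F},\qquad\text{and so}\qquad \sum_i\fa(\pa_iF)\leq\fb(F)\leq\|\cA F\|^2.
\end{equation}
\end{property}

\begin{proof}{Property \ref{prop:Bochner}}
The first two identities follow by differentiating $\cN f$. Differentiating $\Delta w-|\nabla w|^2+V=\la$ gives $\cN\nabla w=\nabla V$ and $\cN H+2H^2=D^2V$. Hence
\[
\ip{\cN F}{HF}-\sum_i\ip{H\pa_iF}{\pa_iF}=\tfrac12\ip{(\cN H)F}{F}=\tfrac12\ip{(D^2V)F}{F}-\|HF\|^2.
\]
Expanding $\|\cN F+2HF\|^2$ now gives the identity in \eqref{eqn:B3}. The inequalities follow from $\|D^2F\|\leq\|\cN F\|$ and $D^2V\geq0$.
\end{proof}

\begin{property}[Semigroup bounds, Chapters 3--5 of \cite{BGL}]\label{prop:semi}
Since $w$ is convex, $P_t=e^{-t\cN}$ satisfies $|\nabla P_tg|\leq P_t|\nabla g|$ and $2t|\nabla P_tg|^2\leq P_t(g^2)$. By duality, $\|P_tg-g\|_1\leq\sqrt{2t}\,\|\nabla g\|_1$. For $g\geq0$ and $\alpha>1$, Wang's Harnack inequality holds:
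\[
(P_tg(z))^{\alpha}\leq P_t(g^{\alpha})(\tilde z)\exp\left(\frac{\alpha|z-\tilde z|^2}{4(\alpha-1)t}\right).
\]
\end{property}

\begin{property}[Exact factorisation]\label{prop:factor}
Write $u=\rho(x)\chi(x,y)$, $q=Q_x(\chi)+|\chi'|_2^2\geq0$ and $\eps=\la-\mu_1$. Then
\[
-\rho''+(E+q)\rho=\la\rho,\qquad\int q\rho^2\ud x\leq\eps,\qquad|\rho'\vphi_1-\rho\vphi_1'|\leq\eps.
\]
\end{property}

\begin{proof}{Property \ref{prop:factor}}
Pair the eigenfunction equation with $\chi(x)$, using $|\chi|_2=1$, to get the equation for $\rho$. The integral bound holds because $\rho$ is a test function for $\mu_1$. The Wronskian vanishes at $\pm\infty$, and its derivative $(q-\eps)\rho\vphi_1$ has negative part of integral at most $\eps$.
\end{proof}

\begin{property}[The ordinary differential operator]\label{prop:ODE}
Suppose that $E$ is convex, $E(x)\geq c|x|-C$ and $\mu_1\leq0$. Then, with constants depending on $c$, $C$ and $k$:

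\smallskip\noindent
\emph{(i)} $|\mu_k|\lesssim1\lesssim\mu_{k+1}-\mu_k$, and each of $|\vphi_k|$, $|\vphi_k'|$, $(E-\mu_k)\vphi_k^2$ and $\int|E'|\vphi_k^2$ is $\lesssim1$.

\smallskip\noindent
\emph{(ii)} The intervals $J$ and $J_k$ have length $\asymp1$. On them, $\vphi_1\gtrsim1$ and $|x|+|E|+|E'|\lesssim1$.

\smallskip\noindent
\emph{(iii)} $-(\log\vphi_1)''\asymp1$ on $J$. On $J_2$ we have $|\vphi_2|\asymp|x-x_2|$, and $\mathrm{dist}(x_2,\pa J_2)\gtrsim1$.
\end{property}

\begin{proof}{Property \ref{prop:ODE}}
We argue by compactness; compare \cite{Je1}, \cite{GJ2}. A sequence of such potentials has a subsequence which converges locally uniformly on a nonempty open interval, and to $\infty$ outside its closure. The eigenvalues converge to the simple eigenvalues of the limiting Dirichlet problem. The eigenfunctions converge uniformly, and locally in $C^2$ inside the interval.

The function $S=(\vphi_k')^2+(\mu_k-E)\vphi_k^2$ vanishes at $\pm\infty$ and has $S'=-E'\vphi_k^2$. So it is positive, and largest where $E$ is least. Integrating $S'$ from a fixed point of the limiting interval shows that $S\lesssim1$. This gives (i), since $|\vphi_k'|$ decreases outwards where $E>\mu_k$.

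Also $S>0$ in the limit. Otherwise $S$ would vanish up to one end of the interval. There $E$ would be constant and $\vphi_k$ a pure exponential, which the growth of $E$ and the boundary condition exclude. Since $-(\log|\vphi_k|)''=S/\vphi_k^2$, each nodal interval has exactly one critical point, and these points converge to interior points. Parts (ii) and (iii) follow.
\end{proof}

\section{Eigenvalue and nodal set estimates}\label{sec:main}

Theorem \ref{thm:main} rests on two propositions. The first holds in every dimension, and so applies to the cross-sections as well.

\begin{prop}\label{prop:form}
\emph{(i)} For unit vectors $a$, functions with $|U|_2=1$, and $0<t\leq\frac12$,
\begin{equation}\label{eqn:K}
|\pa_aU|_2^2\leq3K[a]+Q(U),\qquad\left||\pa_aU|_2^2-K[a]\right|\leq tK[a]+t^{-1}Q(U).
\end{equation}
In particular, $K[e]\leq\la-\min E\leq3K[e]$.

\smallskip\noindent
\emph{(ii)} For all vector fields, $\fa(F)\asymp\|\nabla F\|^2+\ip{KF}{F}$.

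\smallskip\noindent
\emph{(iii)} $K\asymp\Sigma^{-1}$ as quadratic forms, and $\la_2-\la_1\asymp\kappa$.
\end{prop}

We now dilate so that $L=1$, and add a constant to $V$ so that $\la=0$. We assume that $\eta$ is small, and that
\begin{equation}\label{eqn:hyp}
K[e]\lesssim1,\qquad\Cov_m(x,b\cdot y)^2\lesssim\eta\Var_m(b\cdot y)\quad\text{for all }b\in e^{\perp}.
\end{equation}
Let $K_\perp$ be the restriction of the form $K$ to $e^\perp$.

\begin{prop}\label{prop:slice}
Under \eqref{eqn:hyp}, $E$ satisfies the hypotheses of Property \ref{prop:ODE}. There is a constant $\delta>0$ such that for $x\in I=\{E\leq\delta\eta^{-2}\}$ we have $K^x\asymp K_\perp$, and the least eigenvalue of $K^x$ is $\asymp\eta^{-2}$. There is also a vector $v\in e^\perp$ with $K[v]\lesssim\eta$ such that on $I$
\[
|\psi'+v\cdot\nabla_y\psi|_2^2\lesssim\omega:=\eta^2E''+\eta^4(E')^2+\eta^2.
\]
In particular, $|\psi'|_2^2\lesssim\omega+\eta$ on $I$.
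\end{prop}

We prove these in Sections \ref{subsec:form} and \ref{subsec:slice}, after deducing the theorem from them.

\begin{proof}{Theorem \ref{thm:main}}
By Proposition \ref{prop:form}(iii), the direction in (a) satisfies \eqref{eqn:hyp}. If it is taken from a domain $\Om$, it satisfies \eqref{eqn:hyp} for $V_j$ with $j$ large.

Admissible directions also satisfy \eqref{eqn:hyp}. Indeed, $K[e]\leq\Lambda$, and the Poincar\'e inequality for $\rho^2$ together with Property \ref{prop:factor} gives
\begin{equation}\label{eqn:chi}
\iint|\chi(x)-\chi(\tilde x)|_2^2\,\rho(x)^2\rho(\tilde x)^2\ud x\ud\tilde x\lesssim\eps.
\end{equation}
Now $2\Cov_m(x,b\cdot y)$ is the integral of $(x-\tilde x)\int b\cdot y\,(\chi(x)^2-\chi(\tilde x)^2)\ud y$ against the same measure. By Cauchy--Schwarz and the fourth moment bounds from Property \ref{prop:log}, its square is $\lesssim\eps\Var_m(b\cdot y)$.

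It is thus enough to prove (b)--(d) under \eqref{eqn:hyp}. Part (a) then follows from (b) with $k=1$ and the bound $\la-\min E\leq3K[e]\lesssim1$. When $\eta\geq c$, this last bound alone suffices.

\medskip\noindent\emph{Upper bound in (b).}
Let $\zeta(x)$ be a cut-off with $|\zeta'|\lesssim\eta^{-1}$, vanishing within distance $\eta$ of $\R\setminus I$, and equal to $1$ beyond distance $2\eta$. By convexity, $|E'|\lesssim\eta^{-3}$ on its support. Let $i,j\leq k$. By Property \ref{prop:ODE}(i), $|\vphi_j|\lesssim\eta$ within $2\eta$ of $\pa I$. Therefore
\[
\int(\zeta')^2\vphi_j^2\lesssim\eta,\qquad\int(1-\zeta^2)\vphi_j^2\lesssim\eta^2,\qquad\int\zeta^2\vphi_j^2(E')^2\lesssim\eta^{-3}.
\]
Integrating by parts, and using $|\vphi_j|\leq\eta^{-1}\vphi_j^2+\eta$ and $\int_I|E'|\lesssim\eta^{-2}$, we also have
\[
\int\zeta^2\vphi_j^2E''\lesssim\int_I(\eta^{-1}\vphi_j^2+|\vphi_j|)|E'|\lesssim\eta^{-1}.
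\]
So $\int\zeta^2\vphi_j^2|\psi'|_2^2\lesssim\eta$ by Proposition \ref{prop:slice}. The functions $T_j=\zeta\vphi_j\psi$ are orthonormal up to $O(\eta^2)$. As $(\psi,\psi')=0$,
\[
Q(T_i,T_j)=\int\left(\tfrac12(\mu_i+\mu_j)\zeta^2+(\zeta')^2+\zeta^2|\psi'|_2^2\right)\vphi_i\vphi_j\ud x=\mu_j\delta_{ij}+O(\eta).
\]
The min-max principle gives $\la_k\leq\mu_k+C\eta$.

\medskip\noindent\emph{Lower bound in (b).}
We may take $k\geq2$. On each half-line outside $J_k$, $\vphi_k$ is a Neumann eigenfunction of one sign. On $J_k$ it is the $k$-th Neumann eigenfunction.

For $U$ in the span of $u_1,\ldots,u_k$, write $U=\alpha(x)\psi+U^\perp$ with $U^\perp(x)\perp\psi(x)$. Define $\beta$ on $J_k$ by $\beta'=(U',\psi)$, with $\beta=\alpha$ at the left endpoint. Then $\alpha'-\beta'=(U^\perp,\psi')$. Since $\int_{J_k}|\psi'|_2^2\lesssim\eta$, we get
\[
\sup_{J_k}|\alpha-\beta|\lesssim\eta^{1/2}X,\qquad X^2=\int_{J_k}|U^\perp|_2^2\ud x.
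\]
Choose $U$ with $|U|_2=1$ so that $\beta$ is orthogonal to the first $k-1$ Neumann eigenfunctions on $J_k$. The half-lines contribute a nonnegative amount to $Q(U)-\mu_k|U|_2^2$, as one sees by testing with $|U(x)|_2$. The cross-sections over $J_k$ have spectral gap $\asymp\eta^{-2}$. Hence
\[
\la_k-\mu_k\geq\int_{J_k}\left((\beta')^2+(E-\mu_k)\beta^2\right)\ud x-C\eta^{1/2}X+c\eta^{-2}X^2\geq-C\eta^3.
\]
Applying this up to $k+1$ shows that the first $k$ gaps $\la_{j+1}-\la_j$ are $\gtrsim1$. Since $Q(T_j)=\la_j+O(\eta)$, expanding $T_j$ in eigenfunctions gives $|T_j-u_j|_2^2\lesssim\eta$, by induction on $j$. This completes (b).

\medskip\noindent\emph{Part (c).}
Let $\rho_k(x)=|u_k(x)|_2$. Then $\rho_k-|\vphi_k|$ is $O(\eta^{1/2})$ in $L^2$ and bounded in $H^1$, so it is uniformly $O(\eta^{1/4})$. In particular $\rho\asymp1$ on $J\cup J_2$. The Wronskian bound in Property \ref{prop:factor} now gives the first statement. The second follows from Property \ref{prop:ODE}(iii) and the log concavity of $\rho$.

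\medskip\noindent\emph{Part (d).}
We have $\rho_2''\geq(E-\la_2)\rho_2$ in distributions. Take $\vphi_2>0$ on $(x_2,\infty)$. There, integrating from $+\infty$,
\[
\rho_2'\vphi_2-\rho_2\vphi_2'\leq|\la_2-\mu_2|\lesssim\eta,\qquad\text{that is,}\qquad(\rho_2/\vphi_2)'\leq C\eta\vphi_2^{-2}.
\]
At the right endpoint of $J_2$ we have $\rho_2/\vphi_2\geq\frac12$. Integrating back from there, and arguing in the same way on the left, gives
\[
\rho_2(x)\geq c|x-x_2|-C\eta\qquad\text{on }J_2.
\]
The quotient $f=u_2/u$ satisfies $\cN f=\la_2f$ and $\|\nabla f\|\lesssim1$. By Property \ref{prop:semi}, $|\nabla f|\leq e^{Ct}P_t|\nabla f|$. Use the Harnack inequality with $\alpha=2$ and $t=1+|z|$, and average over $\tilde z$ in a fixed ball of measure at least $\frac12$. This gives $|\nabla f(z)|\lesssim e^{C|z|}$.

For $x\in J_2$ and $|y|\leq1$, the density bound in Property \ref{prop:log} then yields $\rho_2(x)\lesssim|f(x,y)|+|y|+\eta$. Thus
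\[
|x-x_2|\lesssim|f(x,y)|+|y|+\eta\qquad\text{for }x\in J_2,
\]
the case $|y|>1$ being trivial. This inequality passes to the limit in $\Om$, and proves the first statement.

For the second, Poincar\'e's inequality on chords gives $K_\perp\geq\pi^2d^{-2}$, so $\eta\lesssim d$. Since $\rho\asymp1$ on $J_2$, every cross-section over $J_2$ meets $\{|y|\leq C\eta\}$, and so lies in $\{|y|\leq Cd\}$. Hence $u_2$ has no zero in the two slabs where $x\in J_2$ and $|x-x_2|>Cd$. By (b) it has opposite signs on them. A zero beyond either slab would produce a third nodal domain, contradicting Courant's theorem.
\end{proof}

\subsection{Proof of Proposition \ref{prop:form}}\label{subsec:form}

\emph{Part (i).} For $\theta>0$, let $\la(\theta)$ be the first eigenvalue of $-\Delta-(\theta-1)\pa_a^2+V$. It is concave, with $\la'(1)=K[a]$. We will show that
\begin{equation}\label{eqn:theta}
\theta\la''(\theta)\geq-\tfrac23\la'(\theta).
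\end{equation}
A dilation in the direction $a$ preserves $\cV$, so it suffices to take $\theta=1$. Let
\[
R=-\pa_a^2u/u=w_{aa}-w_a^2,\qquad g=\cN^{-1}(R-K[a]),\qquad\xi=\nabla\cN^{-1}g,
\]
where $\cN^{-1}$ acts on functions of mean zero. Second order perturbation theory gives $\la''(1)=-2X$, with $X=\ip{R}{g}=\|\nabla g\|^2=\|\cA\xi\|^2$. Integrating by parts, and using that $\xi$ is a gradient,
\[
X=\ip{\nabla R}{\xi}=-\ip{Ha}{\pa_a\xi}=-\ip{w_a}{a\cdot\cN\xi}.
\]
The last two expressions give $X^2\leq2K[a]\ip{H\pa_a\xi}{\pa_a\xi}$ and $X^2\leq K[a]\|\cN\xi\|^2$. So by \eqref{eqn:B3},
\[
X\geq\fb(\xi)\geq3X^2/K[a],
\]
which is \eqref{eqn:theta}.

Thus $\theta^{2/3}\la'(\theta)$ is nondecreasing, and $\la(\theta)\geq\la+3K[a](\theta^{1/3}-1)$ for all $\theta$. Testing with $U$,
\[
Q(U)+(\theta-1)|\pa_aU|_2^2\geq3K[a](\theta^{1/3}-1).
\]
Letting $\theta\to0$ gives the first bound in \eqref{eqn:K}. Taking $\theta=1\pm t$ gives the second, as $3((1+s)^{1/3}-1)\geq s-s^2$ for $|s|\leq\frac12$. The first bound, with $a=e$ and $U$ concentrating on one cross-section, gives $E\geq\la-3K[e]$. The Rayleigh quotient of $u$ gives $\la\geq K[e]+\min E$.

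\medskip\noindent\emph{Part (ii).} For a scalar function $g$, integration by parts gives
\[
\int H[a]g^2\ud m=2|\pa_a(gu)|_2^2-2(u\,\pa_ag,\pa_a(gu)).
\]
Combining this with \eqref{eqn:K} for $U=gu/\|g\|$, we obtain, for every vector $a$ and $0<t\leq\frac12$,
\begin{equation}\label{eqn:H}
\left|\int(H-2K)[a]\,g^2\ud m\right|\lesssim tK[a]\|g\|^2+t^{-1}|a|^2\|\nabla g\|^2.
\end{equation}
Choose an orthonormal basis $e_i$ in which $K$ is diagonal, with entries $\kappa_1\leq\cdots\leq\kappa_n$. Since $0\leq H\leq n\,\mathrm{diag}(H_{ii})$, the upper bound on $\fa(F)$ follows from \eqref{eqn:H}.

For the lower bound, put $\kappa_0=0$. We prove
\begin{equation}\label{eqn:ind}
\ip{KF}{F}\lesssim\fa(F)+\kappa_j\|F\|^2
\end{equation}
by downward induction on $j$. It is trivial for $j=n$, and $j=0$ is the desired bound. Assume it for some $j\geq1$, and dilate so that $\kappa_j=1$. Let $\Pi$ be the projection onto the span of $e_j,\ldots,e_n$. The upper bound, applied to $F-\Pi F$, gives
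\begin{equation}\label{eqn:Pi}
\fa(\Pi F)\lesssim\fa(F)+\kappa_{j-1}\|F\|^2.
\end{equation}
It is enough to show that $\fa(F)\gtrsim\|F\|^2$ whenever $F=\Pi F$. Indeed, \eqref{eqn:ind} then gives $\ip{K\Pi F}{\Pi F}\lesssim\fa(\Pi F)$ for every $F$, and \eqref{eqn:Pi} completes the inductive step.

So let $F=\Pi F$ and $\|F\|=1$, and suppose that $\tau=\fa(F)\leq\frac14$. Set $G=(1+\cA)^{-1}F$. By the spectral theorem,
\[
\|G-F\|^2=\|\cA G\|^2\leq\tau,\qquad\fa(G)\leq\tau.
\]
By \eqref{eqn:B3}, $\fa(\pa_iG)\leq\tau$. Also $\|\pa_iG\|^2\leq\tau$, so \eqref{eqn:ind} applied to $\pa_iG$ gives $\ip{K\pa_iG}{\pa_iG}\lesssim\tau$. The field $g=K^{1/2}\Pi G$ therefore satisfies
\[
\|\nabla g\|^2\lesssim\tau,\qquad\|g\|\geq\|\Pi G\|\geq\tfrac12.
\]
Since $\|G-\Pi G\|^2\leq\tau$, the upper bound also gives $\fa(\Pi G)\lesssim\tau$.

The vectors $a_i=\kappa_i^{-1/2}e_i$, $i\geq j$, have length at most $1$. Apply \eqref{eqn:H} to the vectors $a_i\pm a_l$ and the functions $g_i\pm g_l$. By polarisation,
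\[
\left|\ip{H\Pi G}{\Pi G}-2\|g\|^2\right|\lesssim t\|g\|^2+\tau/t.
\]
Taking $t$ to be a small constant gives $\|g\|^2\lesssim\tau$. Hence $\tau\gtrsim1$, as required.

\medskip\noindent\emph{Part (iii).} By (ii), $\cA\gtrsim K$. Therefore $\Sigma[a]=\ip{\cA^{-1}a}{a}\lesssim K^{-1}[a]$. Conversely, $\int z\otimes\nabla w\ud m=\frac12\mathrm{Id}$ and Cauchy--Schwarz give $\Sigma\geq\frac14K^{-1}$. Applying (ii) to $\nabla(u_2/u)$ gives $\la_2-\la_1\gtrsim\kappa$. A linear test function for $\cN$ gives $\la_2-\la_1\leq L^{-2}\lesssim\kappa$.\hfill$\Box$

\subsection{Proof of Proposition \ref{prop:slice}}\label{subsec:slice}

We begin with two claims which hold for every $V\in\cV$, in any dimension.

\begin{claim}\label{claim:lin}
There is a dimensional constant $\delta_0>0$ with the following property. Suppose that $K^{-1}[b]\leq\delta_0^2\kappa^2$, and let $Y=b\cdot z-\int b\cdot z\ud m$. Let $gu$ be the normalised ground state for $V+Y$, with eigenvalue $\la_b$ and matrix $K_b$. Then $|\la_b-\la|\lesssim\kappa$, $K_b\asymp K$, and $\|\cN(g^2)\|\lesssim\kappa$.
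\end{claim}

\begin{proof}{Claim \ref{claim:lin}}
For $0\leq t\leq4$, let $u_t$ be the ground state for $V+tY$, with eigenvalue $\la+\sigma(t)$ and matrix $K_t$. Then $\sigma(0)=\sigma'(0)=0$. As long as $K_t\geq\frac12K$, perturbation theory and Proposition \ref{prop:form}(iii) give
\[
0\leq-\sigma''\lesssim\kappa^{-1}K^{-1}[b]\leq\delta_0^2\kappa.
\]
So $Q(u_t)=\sigma-t\sigma'\lesssim\delta_0^2\kappa$. For $\delta_0$ small, \eqref{eqn:K} then gives $\frac34K\leq K_t\leq\frac54K$. By continuity, these bounds hold on all of $[0,4]$. In particular, for every function $G$,
\[
-4\int YG^2\ud m\leq\|\nabla G\|^2+C\delta_0^2\kappa\|G\|^2.
\]
Now $\cN g=(\sigma(1)-Y)g$ with $\sigma(1)\leq0$. Multiplying by $g^7$ shows that $G=g^4$ satisfies $\frac7{16}\|\nabla G\|^2\leq-\int YG^2\ud m$. Hence $\|\nabla G\|^2\lesssim\delta_0^2\kappa\|G\|^2$. For $\delta_0$ small, the spectral gap gives $\|g\|_8^8\leq2\|g\|_4^8$. As $\|g\|=1$, H\"older's inequality yields $\|g\|_8\lesssim1$.

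By Property \ref{prop:log}, $\|Y\|_8\lesssim\kappa$, so $\|\cN g\|_4\lesssim\kappa$. Write $g=P_sg+\int_0^sP_r\cN g\ud r$ with $s=1/\kappa$. Property \ref{prop:semi} gives $\|\nabla g\|_4^2\lesssim\kappa$. Finally, $\cN(g^2)=2g\cN g-2|\nabla g|^2$.
\end{proof}

\begin{claim}\label{claim:der}
Let $\gamma(x)=\int y\psi^2\ud y$, and let $\kappa_x$ be the least eigenvalue of $K^x$. Then
\begin{equation}\label{eqn:key}
|\psi'+\gamma'\cdot\nabla_y\psi|_2^2\lesssim E''/\kappa_x.
\end{equation}
Moreover, if $(K^x)^{-1}[b]\leq\delta_0^2\kappa_x^2$, the first eigenvalue $E_b(x)$ of $-\Delta_y+V(x,\cdot)+b\cdot y$ satisfies
\begin{equation}\label{eqn:Eb}
|E_b'-E'-b\cdot\gamma'|\lesssim(\kappa_xE'')^{1/2}.
\end{equation}
\end{claim}

\begin{proof}{Claim \ref{claim:der}}
In this proof $w=-\log\psi$, and $m$, $\nabla$, $\cN$, $\cA$ refer to the cross-section at $x$. Let $f=\pa_xw$, which has mean zero. Differentiating the eigenvalue equation in $x$ gives
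\[
\cN f=V_x-E',\qquad E''=\int V_{xx}\ud m-2\|\nabla f\|^2.
\]
Set $\xi=-2\nabla\cN^{-1}f$. Then $\cA\xi=-2\nabla f$ and $\int\xi\ud m=-2\int yf\ud m=\gamma'$. We evaluate the full Hessian of $V$ on the vector $(1,\xi)$. Using $\nabla V_x=\cA\nabla f$ and \eqref{eqn:B3},
\begin{equation}\label{eqn:deficit}
0\leq\int V_{xx}\ud m+2\ip{\nabla V_x}{\xi}+\ip{(D_y^2V)\xi}{\xi}=E''-\tfrac12\fb(\xi).
\end{equation}
For any constant vector $v$, the field $\xi-v$ is a gradient, and
\begin{equation}\label{eqn:xi}
\cA(\xi-v)=-2\nabla(f+v\cdot\nabla w),\qquad\fa(\xi-v)=4\|f+v\cdot\nabla w\|^2=4|\psi'+v\cdot\nabla\psi|_2^2.
\end{equation}
Take $v=\gamma'$. We use the upper bound in Proposition \ref{prop:form}(ii) with the spectral gap, and then the lower bound with \eqref{eqn:B3}:
\[
\fa(\xi-\gamma')\lesssim\kappa_x^{-1}\sum_i\ip{K^x\pa_i\xi}{\pa_i\xi}\lesssim\kappa_x^{-1}\fb(\xi).
\]
Together with \eqref{eqn:deficit}, this proves \eqref{eqn:key}.

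Let $g\psi$ be the normalised ground state for $V+b\cdot y$. Then $E_b'=\int V_xg^2\ud m=E'+\ip{f}{\cN(g^2)}$. The gradient of a potential has mean zero in its ground state, so $\ip{\nabla w}{\cN(g^2)}=\int g^2\nabla V\ud m=-b$. Thus
\[
E_b'-E'-b\cdot\gamma'=\ip{f+\gamma'\cdot\nabla w}{\cN(g^2)},
\]
and \eqref{eqn:Eb} follows from \eqref{eqn:key} and Claim \ref{claim:lin}.
\end{proof}

We return to the setting of the proposition, where $L=1$, $\la=0$ and \eqref{eqn:hyp} holds.

\medskip\noindent\emph{Step 1: The shape of the cross-sections.}
Since $K\gtrsim\mathrm{Id}$ and $K[e]\lesssim1$, we have $K\asymp1\oplus K_\perp$. So the least eigenvalue of $K_\perp$ is $\asymp\eta^{-2}$, and $\Sigma\asymp1\oplus K_\perp^{-1}$. Apply Claim \ref{claim:lin} with $b=\pm ce$, and then Proposition \ref{prop:form}(i) to $V\pm cx$. This gives $E(x)\geq c|x|-C$, and so Property \ref{prop:ODE} applies.

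Let $a\in e^\perp$ be a unit vector, and $|s|\leq\frac12$. Let $u_s$ be the ground state belonging to $\la(1+s)$ in Section \ref{subsec:form}. By concavity and \eqref{eqn:theta},
\[
Q(u_s)=\la(1+s)-s\la'(1+s)\lesssim s^2K[a].
\]
Hence $|\pa_xu_s|_2^2\lesssim1+s^2K[a]$, by \eqref{eqn:K}. A dilation in the direction $a$ preserves the cross-sections. So Proposition \ref{prop:form}(i) bounds the first eigenvalue of $-\Delta_y-s\pa_a^2+V(x,\cdot)$ from below by $\la(1+s)-3|\pa_xu_s|_2^2$. Testing with $\psi(x)$,
\[
E(x)+sK^x[a]\geq sK[a]-Cs^2K[a]-C.
\]
Take $s=\pm s_0$ with $s_0$ a small constant, and then take $\delta$ small. Since $K[a]\gtrsim\eta^{-2}$, we get $|K^x[a]-K[a]|\leq\frac12K[a]$ for $x\in I$.

\medskip\noindent\emph{Step 2: The curve $\gamma$ is almost straight.}
By Property \ref{prop:ODE}(ii) there is $x_0\in J$ with $|E'(x_0)|+E''(x_0)\lesssim1$. Set $v=\gamma'(x_0)$. If $K_\perp^{-1}[b]\leq c\eta^{-4}$, then \eqref{eqn:Eb} holds on $I$ for both $b$ and $-b$. The functions $E_b'$ and $E_{-b}'$ are both increasing, because $V\pm b\cdot y$ is convex. Comparing their values at $x$ and $x_0$, we find
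\[
|b\cdot(\gamma'(x)-v)|\lesssim|E'(x)-E'(x_0)|+\eta^{-1}\left(E''(x)^{1/2}+E''(x_0)^{1/2}\right).
\]
Taking the supremum over $b$ gives $K[\gamma'-v]\lesssim\omega$ on $I$. With \eqref{eqn:key}, this proves the bound on $\psi'+v\cdot\nabla_y\psi$.

\medskip\noindent\emph{Step 3: The slope $v$ is small.}
Put $\tilde E=E-\min E$. Property \ref{prop:factor} gives $\int(\rho')^2+(\tilde E+q)\rho^2\lesssim1$. So $\int_{\R\setminus I}\rho^2\lesssim\eta^2$, and $\rho^2\lesssim\eta$ on $\pa I$. Integrating by parts on each side of the minimum of $E$,
\begin{equation}\label{eqn:Eprime}
\int_I|E'|\rho^2\lesssim\eta^{-1}+\left(\int_I\tilde E^2\rho^2\right)^{1/2}\lesssim\eta^{-1}.
\end{equation}
By the cross-sectional gap, $|\chi-\psi|_2^2\lesssim\eta^2q$ on $I$. Thus the complement of $I_0=\{x\in I:|\chi-\psi|_2\leq\frac12\}$ has $\rho^2$-measure $\lesssim\eta^2$.

Choose $b$ with $K_\perp^{-1}[b]=1$ and $b\cdot v=K[v]^{1/2}$. Then $b\cdot y$ has bounded moments with respect to $m$, and bounded variance with respect to $\psi(x)^2$ for $x\in I$. For $x\in I_0$, let $D=\int b\cdot y\,\chi^2\ud y-b\cdot\gamma$. Then
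\[
|D|=\left|\int b\cdot(y-\gamma)(\chi^2-\psi^2)\ud y\right|\leq|\chi-\psi|_2\left(|D|+|(b\cdot y)\chi|_2+C\right),
\]
so $|D|\lesssim\eta q^{1/2}(1+|(b\cdot y)\chi|_2)$. Let $\bar x$ be the $\rho^2$-mean of $x$ over $I_0$. By Cauchy--Schwarz on $I_0$ and on its complement,
\[
\Cov_m(x,b\cdot y)=\int_{I_0}(x-\bar x)\,b\cdot\gamma(x)\,\rho^2\ud x+O(\eta).
\]
By Step 2 and the convexity of $E$, for $x\in I$,
\[
\left|b\cdot\big(\gamma(x)-\gamma(x_0)-(x-x_0)v\big)\right|\lesssim\left|\int_{x_0}^x\omega^{1/2}\right|\lesssim\eta(1+|x|)\left(1+|E'(x)|+\tilde E(x)\right)^{1/2}.
\]
Inserting this and using \eqref{eqn:Eprime}, we obtain
\[
\Cov_m(x,b\cdot y)=K[v]^{1/2}\int_{I_0}(x-\bar x)^2\rho^2\ud x+O(\eta^{1/2}).
\]
The integral is $\asymp1$. So \eqref{eqn:hyp} gives $K[v]\lesssim\eta$.\hfill$\Box$

\section{Location of the maximum}\label{sec:max}

We keep the normalisation of Section \ref{sec:main}. Set $\tilde e=e+v$ and $J_0=\{\vphi_1\geq\frac34\max\vphi_1\}$. The sharp estimate in three dimensions will come from the following proposition, which holds for every $n$ and is proved in Section \ref{subsec:line}.

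\begin{prop}\label{prop:line}
\emph{(i)} If $|y_0|\lesssim\eta$, the function $\sigma(x)=\log\vphi_1(x)-\log u(x,y_0+xv)$ satisfies
\[
\sigma'(x)\leq\sigma'(\tilde x)+C\eta\qquad\text{for all }x<\tilde x\text{ in }J_0.
\]
\emph{(ii)} There is a unit vector $a\in e^\perp$ such that, for all $x,\tilde x\in J$ and every slab $S=\{|a\cdot y-t|<r\}$,
\[
\int_S\left|\chi(x,y+xv)^2-\chi(\tilde x,y+\tilde xv)^2\right|\ud y\lesssim r.
\]
\end{prop}

\begin{proof}{Theorem \ref{thm:max}(a)}
By \eqref{eqn:chi} and Theorem \ref{thm:main}(b), there is $\hat x$ such that the log concave function $U=\vphi_1(x)\chi(\hat x,y)$ satisfies $|u-U|_2^2\lesssim\eta$. Change the $y$ variables linearly, and renormalise in $L^2$, so that $\Sigma\asymp\mathrm{Id}$. By Property \ref{prop:log}, $\max u\asymp1$ and $|z^*|\lesssim1$, and there is a convex set $B$ in the unit ball, of volume $\gtrsim1$, on which $u,U\geq c$.

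Let $s=\eta^{1/(n+2)}$. For any $z$, on the set $(1-s)z+sB$ we have $u\geq u(z)^{1-s}c^s$ and $U\geq U(z)^{1-s}c^s$. This set contains a point where $|u-U|\lesssim\eta^{1/2}s^{-n/2}=s$.

Taking $z$ to be a maximum point of $U$ gives $\max U\leq\max u+Cs$. Taking $z=z^*$ then gives a point $(\tilde x,\tilde y)$ within $Cs$ of $z^*$ at which $U\geq\max U-Cs$. So $\vphi_1(\tilde x)\geq(1-Cs)\max\vphi_1$, and Property \ref{prop:ODE}(iii) gives $|x^*-x_1|\lesssim s^{1/2}$.
\end{proof}

\begin{proof}{Theorem \ref{thm:max}(b)}
Here we work on the domain $\Om\subset\R^3$ itself, with $L=1$. Along a subsequence of the $V_j$, the vectors $v$ and $a$ converge. So Proposition \ref{prop:line} holds for $\Om$, with (i) restricted to points of the line which lie in $\Om$. By part (a), $J_0$ contains an interval $|x-x^*|\leq c$.

Let $r=\frac12\la_1(\Om)^{-1/2}$. Since $\la_1(\Om)=\mathrm{tr}\,K$, Proposition \ref{prop:form}(iii) shows that $r^2$ is comparable to the least eigenvalue of $\Sigma$. So $r\lesssim\eta$ and $\max u^2\asymp(\eta r)^{-1}$. On a convex domain, $|\nabla u|\leq\la_1^{1/2}\max u$ \cite{PS}. Hence $u\geq\frac12\max u$ on the ball $B$ of radius $r$ about $z^*$, and $\int_Bu^2\asymp r^2/\eta$. This is where we use $n=3$.

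For $|s|\leq c$, extend $u$ by zero and set
\[
\tilde u(z)=u(z+s\tilde e)\,\rho(x^*)/\rho(x^*+s).
\]
The function $\log\rho$ is uniformly Lipschitz on $J$. So Proposition \ref{prop:line}(ii) gives
\[
\int_B|\tilde u^2-u^2|\lesssim r^2+r\int_Bu^2\lesssim\eta\int_Bu^2.
\]
In particular, $\tilde u>0$ on all but a fraction $O(\eta)$ of $B$. By the convexity of $\Om$, it is positive on the concentric half of $B$. There $\tilde u-u$ solves the eigenfunction equation, and $|\tilde u-u|\leq|\tilde u^2-u^2|/u$ has mean $\lesssim\eta\max u$. Interior estimates give $|\tilde u(z^*)-u(z^*)|\lesssim\eta u(z^*)$.

Define $\sigma$ using the line through $z^*$, which is permitted since $|y^*|\lesssim\eta$. The last estimate and Theorem \ref{thm:main}(c) show that $|\sigma(x^*+s)-\sigma(x^*)|\lesssim\eta$ for $|s|\leq c$. So on each side of $x^*$ there is a point where $|\sigma'|\lesssim\eta$. By Proposition \ref{prop:line}(i), $|\sigma'(x^*)|\lesssim\eta$. But $\nabla u(z^*)=0$, so $|\sigma'(x^*)|=|(\log\vphi_1)'(x^*)|\asymp|x^*-x_1|$.
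\end{proof}

\begin{proof}{Theorem \ref{thm:max}(c)}
We first construct a potential on $\R\times\R^{n-2}$. Let $N$ be large, and put $R=N^{-2/(n-1)}$ and $s=|y|$. Let $M$ be the convolution of $\max(t,0)$ with an even mollifier which is positive exactly on $(-1,1)$. Let $p(t)=2+\log(1+e^t)$, and define
\[
V(x,y)=\frac{x^2}{N^4}+s^2+s+R\,M\!\left(p(x/N)-\frac sR\right).
\]
The last two terms form a smoothed maximum of $s$ and $Rp(x/N)$, so $V\in\cV$.

The final term has expectation $O(R^{n-1})=O(N^{-2})$ in the ground state of the first three terms. It follows that $\int u_x^2+N^{-4}x^2u^2\lesssim N^{-2}$ and $\int|\nabla_yu|^2+s^2u^2\lesssim1$. By symmetry $\Sigma$ is diagonal. Together with $\Sigma\geq\frac14K^{-1}$, this shows that $L\asymp N$, $\ell\asymp1$, and $e$ is the direction of the $x$-axis. Also $y^*=0$ and $|x^*|\lesssim N$. Near $z^*$, on a scale of order one, $V-\la$ is uniformly bounded and Lipschitz. So the Harnack inequality and Schauder estimates give $|\nabla w|+|H|\lesssim1$ on the unit ball about $z^*$.

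By $\cN H+2H^2=D^2V$ and radial symmetry in $y$, the function $Z=-w_{xs}$ satisfies
\[
\cN Z+\left(\frac{n-3}{s^2}+2w_{xx}+2w_{ss}\right)Z=\frac1Np'(x/N)\,M''\!\left(p(x/N)-\frac sR\right)\geq0.
\]
Testing with the negative part of $Z$ gives $Z\geq0$. Consider a ball of radius $R/2$ centred at a point $z_0$ with $x=x^*$ and $s=Rp(x^*/N)$. On it, the right hand side is $\gtrsim1/N$, and the zeroth order coefficient is $\lesssim R^{-2}$. Comparison with $cN^{-1}(R^2/4-|z-z_0|^2)$ shows that $Z\gtrsim R^2/N$ on the concentric half of this ball.

As $w_x(z^*)=0$, we deduce that $w_x(x^*,y)\leq0$ for all $y$, and $w_x(x^*,y)\leq-cR^3/N$ for $|y|\geq CR$. The set $\{|y|\leq CR\}$ has $\chi(x^*)^2$-measure $O(R^{n-2})$. Therefore
\[
(\log\rho)'(x^*)=-\int w_x\chi^2\ud y\gtrsim R^3/N.
\]
For $n\geq8$, this is much larger than $N^{-2}$. If $x^*\in J$, Theorem \ref{thm:main}(c) and Property \ref{prop:ODE}(iii) give $|x^*-x_1|\gtrsim NR^3\asymp L\eta^{6/(n-1)}$. If $x^*\notin J$, then $|x^*-x_1|\gtrsim L$.

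To obtain a domain in $\R^n$, let
\[
\Om_h=\left\{(x,y,t):|t|<\tfrac{\pi h}2\left(1-\tfrac12h^2V(x,y)\right)\right\},
\]
which is bounded and convex. The first eigenvalue of the $t$-interval, minus $h^{-2}$, is at least $V$, and tends to $V$ locally uniformly as $h\to0$. The second eigenvalue exceeds it by at least $3h^{-2}$. So, by the min-max argument of Property \ref{prop:approx}, the ground state of $\Om_h$, rescaled in $t$, converges in $L^2$ to a multiple of $u(x,y)\cos t$. Likewise its cross-sectional eigenvalues, minus $h^{-2}$, converge to $E$. By log concavity, $L$, $\ell$, $x^*$ and $x_1$ converge to those of $V$. By symmetry $e$ is unchanged. Taking $h$ small in terms of $N$ completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:line}}\label{subsec:line}

\emph{Part (i).} Let $W=-\log\vphi_1$ and $z(x)=(x,y_0+xv)$. Then $\sigma''=H[\tilde e](z(x))-W''$, and we must show that $\int_{J_0}(\sigma'')_-\lesssim\eta$. We will truncate $H$ to obtain a supersolution, whose values on the line are bounded below by its cross-sectional means. A bar denotes the mean with respect to $\chi(x)^2\ud y$.

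Let $\theta(x)$ be a cut-off supported in $J$, equal to $1$ on $J_0$, with two bounded derivatives. Let $\Theta'=\theta$. Then
\[
\cN\Theta=h+2\theta(w_x-W'),\qquad h=2\theta W'-\theta'.
\]
Since $w_x=-\rho'/\rho-\chi'/\chi$, Property \ref{prop:factor} gives $\|\theta(w_x-W')\|^2\lesssim\eta$. Set $F=\nabla\cN^{-1}(h-\int h\ud m)$. Then $\cA F=h'e$, so $\|HF\|\lesssim1$ by \eqref{eqn:B3}. Also $\fa(\theta e-F)\lesssim\eta$ by Property \ref{prop:Bochner}, and $\fa(\theta v)\lesssim\eta$ by Proposition \ref{prop:form}(ii). So $\theta\tilde e=F+G$, with $\ip{HG}{G}\lesssim\eta$.

Let $B=H(1+\eta H)^{-1}$ and $g=B[\tilde e]$. The matrix $H-B$ is at least $\eta B^2$, and at most each of $H$ and $\eta H^2$. The decomposition of $\theta\tilde e$ therefore gives
\begin{equation}\label{eqn:trunc}
\eta\int\theta^2|B\tilde e|^2\ud m\leq\int\theta^2(H[\tilde e]-g)\ud m\lesssim\eta.
\end{equation}
With $T=(1+\eta H)^{-1}$, we compute
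\[
\cN B=T(\cN H)T+2\eta\sum_iT(\pa_iH)T(\pa_iH)T\geq-2B^2.
\]
Hence $\cN g\geq-2|B\tilde e|^2\geq-2g/\eta$. Test the first of these inequalities with $\theta^2(1+g)^{-1/2}$. Using \eqref{eqn:trunc} and $\int g\ud m\leq2K[\tilde e]\lesssim1$, we get
\[
\int\theta^2(1+g)^{-3/2}|\nabla g|^2\ud m\lesssim1.
\]
Also $\|\theta g\|\lesssim1$, by \eqref{eqn:trunc}. By H\"older's inequality, $\Gamma=\theta^2g$ satisfies $\|\nabla\Gamma\|_{\alpha}\lesssim1$ with $\alpha=8/7$.

Let $\Gamma_1=P_{\eta^2}\Gamma$. From $\cN g\geq-2g/\eta$ and $g\geq\Gamma$, we have the pointwise bound
\begin{equation}\label{eqn:point}
H[\tilde e]\geq g\geq e^{-2\eta}\Gamma_1.
\end{equation}
For $x\in J$, the log concave density $\chi(x)^2$ has second moment $\lesssim\eta^2$, by Property \ref{prop:log}. So it gives mass at least $\frac12$ to a ball $\{|y|\leq C\eta\}$, which we may take to contain $y_0+xv$. The $L^1$ Poincar\'e inequality gives
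\[
|\Gamma_1(z(x))-\overline{\Gamma_1}(x)|\lesssim\eta\sup_{|y|\leq C\eta}|\nabla\Gamma_1(x,y)|+\eta\,\overline{|\nabla\Gamma_1|}(x).
\]
For $x\in J_0$, apply the Harnack inequality of Property \ref{prop:semi} and average over $\{|\tilde x-x|\leq\eta,\ |\tilde y|\leq C\eta\}$, which has measure $\gtrsim\eta$. This gives
\[
\sup_{|y|\leq C\eta}|\nabla\Gamma_1(x,y)|^{\alpha}\lesssim\eta^{-1}\int_{|\tilde x-x|\leq\eta}P_{\eta^2}(|\nabla\Gamma|^{\alpha})\ud m.
\]
The right hand side has bounded integral in $x$. In addition, $\|\nabla\Gamma_1\|_1\lesssim1$ and $\|\Gamma_1-\Gamma\|_1\lesssim\eta$. Combining these bounds with \eqref{eqn:trunc},
\begin{equation}\label{eqn:mean}
\int_{J_0}\left|\Gamma_1(z(x))-\overline{H[\tilde e]}(x)\right|\ud x\lesssim\eta.
\end{equation}
Finally, differentiate $\rho^2=\int u(x,y+xv)^2\ud y$ twice, and use Property \ref{prop:factor}. On $J$ this gives
\[
\overline{H[\tilde e]}=-(\log\rho)''+2\Var_{\chi^2}(\pa_{\tilde e}w)\geq W''-q-C\eta.
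\]
Since $\int_Jq\lesssim\eta$, part (i) follows from \eqref{eqn:point} and \eqref{eqn:mean}.

\medskip\noindent\emph{Part (ii).} Choose a unit vector $a\in e^\perp$ with $K[a]\lesssim\eta^{-2}$, and write $|U|_*=\int|\pa_aU|\ud y$. Then $\int_S|U|\ud y\leq r|U|_*$, so it is enough to bound the difference in this norm by a constant.

Since $\rho$ is log concave, Property \ref{prop:factor} gives the pointwise bound $q\leq(\rho'/\rho)^2+\la-E\lesssim1$ on $J$. So for every $x\in J$ we have $Q_x(\chi-\psi)\lesssim1$ and $|\chi-\psi|_2\lesssim\eta$. By \eqref{eqn:K} on the cross-section, $|\pa_a(\chi-\psi)|_2\lesssim1$ and $|\pa_a(\chi+\psi)|_2\lesssim\eta^{-1}$. Thus $|\chi^2-\psi^2|_*\lesssim1$.

It remains to compare the functions $\psi(x,y+xv)^2$ for different $x$. In the notation of the proof of Claim \ref{claim:der}, let $\tilde f=f+v\cdot\nabla w$, so that $\|\tilde f\|^2\lesssim\omega$. By \eqref{eqn:xi},
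\[
\pa_a\tilde f=-\tfrac12a\cdot\cN\xi-a\cdot H(\xi-v).
\]
Using \eqref{eqn:deficit} and Cauchy--Schwarz,
\[
\|\pa_a\tilde f\|_1\lesssim(E'')^{1/2}+K^x[a]^{1/2}\fa(\xi-v)^{1/2}\lesssim\eta^{-1}\omega^{1/2}.
\]
Hence $|(\pa_x+v\cdot\nabla_y)\psi^2|_*=2|\tilde f\psi^2|_*\lesssim\eta^{-1}\omega^{1/2}$. By Property \ref{prop:ODE}(ii), $\int_J\omega\lesssim\eta^2$, so this has bounded integral over $J$.\hfill$\Box$

\end{document}
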